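# All large trees are harmonious

Claude

*Autonomous unpublished manuscript*

**Abstract.** Graham and Sloane conjectured in 1980 that every tree is harmonious. We prove this for all sufficiently large trees. More strongly, for large $n$, the vertices of any $n$-vertex tree can be labelled bijectively by $\mathbb Z_n$ so that the sums along its edges are distinct. Müyesser and Pokrovskiy recently proved this for trees of bounded degree. We need no assumption on the degrees.

## 1. Introduction

Many labelling problems ask for numbers on the vertices of a tree under which all edges receive different values. The best known additive problem of this kind is due to Graham and Sloane [6], who came to it from additive bases and coding theory. They call a tree $T$ with $n$ edges *harmonious* if there is a surjection $\phi\colon V(T)\to\mathbb Z_n$ for which the sums $\phi(x)+\phi(y)$, $xy\in E(T)$, are distinct.

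**Conjecture 1.1** (Graham and Sloane [6]). *Every tree is harmonious.*

The conjecture has been verified for caterpillars [6], for trees with at most 31 vertices [3], and for many special families listed in Gallian's survey [4]. Montgomery, Pokrovskiy and Sudakov [13] proved an approximate version with $n+o(n)$ labels.

For an abelian group $G$, let $K_G$ be the complete graph on $G$ in which $xy$ has colour $x+y$. A subgraph is *rainbow* if no colour is repeated on it. Müyesser and Pokrovskiy [16] determined, for fixed $\Delta$ and large $|G|$, which $|G|$-vertex trees of maximum degree at most $\Delta$ have a rainbow copy in $K_G$. There are three obstructions, and none of them occurs in a cyclic group, so Conjecture 1.1 follows for large trees of bounded degree. For paths, Bowtell, Montgomery, Müyesser and Pokrovskiy [1] have since obtained results that hold in every proper colouring.

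Large degrees create many further obstructions in general groups, as shown by Jamison and Kinnersley [10]. We show that they create none in large cyclic groups.

**Theorem 1.2.** *There is an $n_0$ such that, for all $n\ge n_0$, every $n$-vertex tree has a rainbow copy in $K_{\mathbb Z_n}$.*

This removes the degree hypothesis from the cyclic case of the main theorem of [16]. It confirms Conjecture 1.2 of that paper, a special case of a conjecture of Hovey [9], for large $n$.

**Corollary 1.3.** *Every tree with at least $n_0$ edges is harmonious.*

The deduction is the one in [16]. Delete a leaf and apply Theorem 1.2. Then label the leaf so that its edge receives the one unused colour.

## 2. Overview and the interval theorem

**Organisation of the paper.** This section states two results and derives Theorem 1.2 from them. Section 3 collects tools. The first result is proved in Section 4 by absorption, and the second in Section 5 by explicit constructions.

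A labelling of some of the vertices of a tree is *rainbow* if the labels are distinct and the edges with both ends labelled have distinct colours. A leaf whose parent has label $x$ uses a label $y$ and the colour $y+x$. We call it a *step of length $x$*. Intervals are intervals of integers, and we omit inessential rounding.

Large stars prevent a tree from being spread randomly over the group. Instead, we pack their leaves into one arc of $\mathbb Z_n$ using a theorem of M. Hall. The rest of the tree must then fill the complementary arc exactly. This arc may be very short, so the problem becomes one about integers.

A set $B$ of vertices in a rooted tree is *closed* if it contains the root and the lowest common ancestor of any two of its vertices, and no vertex outside $B$ has two neighbours in $B$. Each component of $T-B$ then sends at most two edges to $B$.

**Theorem 2.1.** *Fix $\varepsilon>0$ and let $M\to\infty$. Let $T$ be a rooted $M$-vertex tree, and let $\phi\colon B\to[1,M^{1/10}]$ be a rainbow labelling of a closed set $B$. Suppose that:*

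- *(a) every component of $T-B$ has at most $M^{1-\varepsilon}$ vertices;*
- *(b) only $o(M)$ leaves have a neighbour in $B$, and at least two leaves lie outside $B$;*
- *(c) for each fixed $N$, the vertices of degree at least $M/N$ have labels $O(N^3)$.*

*Let $V,C\subseteq\mathbb Z$ have sizes $M$ and $M-1$, and differ from $[-M/2,M/2]$ only within distance $M^{1/10}$ of its ends. Then, for large $M$, there is an integer $t$ such that $\phi$ extends to a rainbow labelling of $T$ with label set $V+t$ and colour set $C+t$.*

The proof builds on several earlier ideas. We use Montgomery's distributive absorption [12]. The absorption of pairs $\{x,-x\}$ comes from Müyesser and Pokrovskiy [15], and the role of sums weighted by degrees from [16]. Separating leaves, bare paths and large stars follows the proof of Ringel's conjecture [14]. Lemma 3.6 below plays the part of regularity boosting in [5].

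For a tree $T$, let $m$ be the number of non-leaves. Let $d_1\ge d_2\ge\dots$ be the numbers of leaves adjacent to them, with $d_i=0$ for $i>m$.

**Theorem 2.2.** *There is an absolute constant $C_0$ such that an $n$-vertex tree has a rainbow copy in $K_{\mathbb Z_n}$ in each of the following cases:*

- *(i) $n$ is sufficiently large in terms of $m$ and $d_2$;*
- *(ii) $d_2$ is sufficiently large in terms of $m$ and $d_3$;*
- *(iii) $d_3\ge m^{C_0}$.*

*Proof of Theorem 1.2 via Theorems 2.1 and 2.2.* Take a sequence of counterexamples with $n\to\infty$. By Theorem 2.2, we have $d_3<m^{C_0}$ and $m\to\infty$.

For a set $B$ of non-leaves, let $T_B$ be $T$ without the leaves adjacent to $B$. Let $B_0$ consist of the two vertices with most leaves, and root $T$ at one of them. Given $B_i$, put $M_i=|T_{B_i}|$. Lemma 3.5 gives a closed set $B_{i+1}\supseteq B_i$ of at most $4(|B_i|+m^{1/50})$ non-leaves which cuts $T_{B_i}$ into components of size at most $M_i/m^{1/50}$. Since $m\le M_i\le m^{C_0+2}$, some $i=O(1)$ has $M_{i+1}\ge M_i/m^{1/100}$. Put $B=B_{i+1}$. Then $|B|=O(m^{1/50})$, and the components of $T_B-B$ have size at most $|T_B|^{1-\varepsilon}$ for an absolute $\varepsilon>0$.

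Order $B$ by decreasing number of non-leaf neighbours. Label it by the greedy Sidon sequence of positive integers, whose $j$th term is $O(j^3)$. Let $Q=O(m^{3/50})$ be the largest label.

Fix two leaves of $T$. Let the other leaves adjacent to $B$ be steps of lengths $x_1,\dots,x_{k-1}$. Theorem 3.1 gives distinct $y_j\in\mathbb Z_k$ with distinct sums $y_j+x_j$. After a translation, the $y_j$ are $1,\dots,k-1$. Give the $j$th leaf the label $y_j$ if $y_j+x_j\le k-1$ in $\mathbb Z$. This labels all but at most $Q$ of these leaves. Let $T'$ be the tree obtained by deleting the labelled leaves, and put $M=|T'|$.

In $\mathbb Z_n$, the unused labels are the arc $[k,n]$ and some points within distance $Q$ of it. The same holds for the unused colours, with at most one exception. Discard that exception, or the colour $n$ if there is none. After a common translation, the unused labels and colours are therefore represented by sets $V,C$ as in Theorem 2.1.

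That theorem applies to $T'$. Finally, translate the labels of the deleted leaves by the same total amount as $V$. Their colours move by that amount too, so we obtain a rainbow copy of $T$, a contradiction. ∎

## 3. Preliminaries

We write $\alpha\gg\beta$ when $\beta$ is sufficiently small in terms of $\alpha$. The inequalities of Hoeffding, Azuma and McDiarmid are used in their standard forms.

### 3.1. Matching theorems

**Theorem 3.1** (Hall [7]). *For any $x_1,\dots,x_{k-1}\in\mathbb Z_k$, there are distinct $y_1,\dots,y_{k-1}\in\mathbb Z_k$ with distinct sums $y_j+x_j$.*

In a hypergraph with non-negative edge weights, the *load* of a vertex, or of a pair of vertices, is the total weight of the edges containing it.

**Theorem 3.2** (Kahn [11]). *For all $r$ and $\theta>0$ there is $\kappa>0$ with the following property. Suppose that edges have size at most $r$, vertices have load at most $1$, and pairs have load less than $\kappa$. Then there is a matching whose size is at least $1-\theta$ times the total weight.*

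**Theorem 3.3** (Haxell [8]). *Suppose that each edge of a hypergraph has one vertex in $A$ and at most $r$ outside $A$. Suppose that, for each non-empty $A'\subseteq A$ and each set $F$ of at most $2r|A'|$ vertices outside $A$, some edge meets $A'$ and avoids $F$. Then some matching covers $A$.*

**Lemma 3.4** (Montgomery [12, Lemma 10.7]). *For large $h$ there is a bipartite graph of maximum degree at most $100$ with classes $U$ and $U'\cup U''$, where $|U|=3h$ and $|U'|=|U''|=2h$, such that $U$ can be perfectly matched to $U'$ together with any $h$ vertices of $U''$.*

### 3.2. Dividing trees

**Lemma 3.5.** *Let $S_0$ contain the root of $T$, and let $s\ge1$. There is a closed set $S\supseteq S_0$ of size at most $4(|S_0|+|T|/s)$ such that the components of $T-S$ have size at most $s$ and $S\setminus S_0$ contains no leaf.*

*Proof.* Repeatedly take a deepest vertex whose remaining subtree has more than $s$ vertices, add it to $S_0$, and remove that subtree. Next add all lowest common ancestors. Finally add each vertex whose parent and one of whose children are in the set. Each of the last two operations at most doubles the size. The last creates no new common ancestor and no new vertex with two neighbours in the set. ∎

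### 3.3. Couplings on an interval

Call a probability measure $\alpha$ on $I=[-L,L]$ *$(D,\theta)$-flat* if its atoms are at most $D/|I|$ and its $\ell^1$-distance from the uniform measure is at most $\theta$.

Write $\bar\alpha$ for its mean. The *tilt* of $\alpha$ with mean $\mu$ multiplies $\alpha(y)$ by $1+(\mu-\bar\alpha)(y-\bar\alpha)/\operatorname{Var}\alpha$. This factor is $1+O(\theta)$ when $\theta$ is small and $\mu=O(\theta L)$. An average of tilts of $\alpha$ is the tilt with the average mean.

**Lemma 3.6.** *Let $1/D\gg\theta\gg1/L$. Let $\alpha_1,\alpha_2,\alpha_3$ be $(D,\theta)$-flat, with means summing to zero. Then there is a probability measure $w$ on the solutions of $x_1+x_2+x_3=0$ with marginals $\alpha_i$ and with $w(x)\le 9L\prod_i\alpha_i(x_i)$.*

*Proof.* Let $w_0$ be the probability measure on solutions in $I^3$ proportional to $\max_i|x_i|$. This is a discrete form of a known coupling of three uniform variables with constant sum. Its marginals are uniform, since for $0\le x_1\le L$ the weights add up to
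$$x_1(x_1+1)+2\sum_{j=x_1+1}^L j=L(L+1).$$
All expectations below refer to $w_0$.

On triples $f=(f_1,f_2,f_3)$ of functions on $I$, define
$$(Af)_i(x)=\mathbb E[f_1(x_1)+f_2(x_2)+f_3(x_3)\mid x_i=x].$$
Let $\mathcal N$ consist of the triples $f_i(x)=a_i+bx$ with $\sum a_i=0$, and let $\Pi$ be the orthogonal projection onto $\mathcal N$.

We claim that $A+\Pi$ has an inverse which is bounded in the supremum norm, uniformly in $L$. Otherwise there are $f$ of norm $1$ with $(A+\Pi)f\to0$ as $L\to\infty$. The conditional laws given $x_i=x$ and given $x_i=x+1$ differ by $O(1/L)$ in $\ell^1$. So each $f_i$ is within $o(1)$ of an $O(1)$-Lipschitz function of $x/L$, and a subsequence converges uniformly to a continuous triple $F$ of norm $1$. Moreover,
$$\langle f,(A+\Pi)f\rangle=\mathbb E(f_1+f_2+f_3)^2+\|\Pi f\|_2^2\to0.$$
Thus $F_1(x_1)+F_2(x_2)+F_3(x_3)=0$ on the hexagon of real solutions in $[-1,1]^3$. By Cauchy's functional equation, the $F_i$ are affine with a common slope, and their constant terms sum to zero. Now $\Pi f\to0$ forces $F=0$, a contradiction.

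Put $\rho_i=|I|\alpha_i$. For $\{i,j,k\}=\{1,2,3\}$, define $(A'f)_i$ like $(Af)_i$ with the extra factor $\rho_j(x_j)\rho_k(x_k)$, and put $b_i=1-\mathbb E[\rho_j\rho_k\mid x_i]$. Conditional atoms of $w_0$ are at most $1/L$, so $\|A'-A\|$ and $\|b\|$ are $O(D\theta)$. Hence $(A'+\Pi)f=b$ has a solution with $\|f\|\le1/3$. Set
$$w=w_0\,\rho_1\rho_2\rho_3\,(1+f_1+f_2+f_3).$$
Its marginals are $\alpha_i(1-g_i)$, where $g=\Pi f$. We have $\sum_i g_i(x_i)=0$ on solutions, and $\sum_i\int g_i\,d\alpha_i=0$ by the hypothesis on the means. Integrating the first identity against $w$ gives $\sum_i\int g_i^2\,d\alpha_i=0$. So $g=0$, and $w$ is as required. ∎

## 4. Embedding trees into intervals

We now prove Theorem 2.1. We may assume that $\varepsilon\le1/10$ and, passing to a subsequence, that the proportion of leaves converges. Call $T$ *path-like* if the limit is $0$, *leafy* if it is $1$, and *mixed* otherwise.

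In the mixed case, fix $0<c\le1/2$ such that there are at least $cM$ leaves and $cM$ non-leaves. In the other cases put $c=1/2$. Choose constants
$$c,\varepsilon\gg\eta\gg\delta\gg p\gg\xi\gg\gamma.$$
The constant in an expression such as $O(\delta M)$ depends only on parameters to the left of the one displayed.

Let $t_0=2M^{1-\varepsilon/2}$. In the path-like case, add to $t_0$ the geometric mean of $M$ and the number of leaves. Choose $L=M/2-o(M)$ so that $I=[-L,L]$ lies in $V+t$ and $C+t$ whenever $|t|\le t_0$. All these sets lie in $[-L',L']$ for some $L'=(1+o(1))L$. Until the last subsection we only use labels and colours in $I$.

We regard labels and colours as two separate copies of $\mathbb Z$, and call both *elements*. A *pair* is a set $\{x,-x\}$ of elements of one kind.

To label vertices *greedily* is to go from the root down, choosing labels in $[-\eta L,\eta L]$ so that no used or reserved element is taken. Whenever we do this, only $O(\delta M)$ elements are unavailable and each vertex has at most two labelled neighbours, so it succeeds.

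### 4.1. Slots

In the path-like case, a *slot* is a path of seven unlabelled vertices of degree $2$ between two labelled *ends*, and we put $\lambda=2$. In the other cases, a slot is an unlabelled leaf with a labelled parent, its end, and $\lambda=1$. To *fill* a slot is to label its vertices.

We choose a set $X$ of $\Theta(\delta M)$ slots, matched into *pairs* whose end labels are negatives of each other. The partner of a slot $\sigma$ is written $-\sigma$.

**The path-like case.** Set aside two leaves outside $B$. Greedily label their neighbours and all other vertices of degree different from $2$. If the colour $0$ is unused, use it on an edge far from these $o(M)$ vertices. Now choose $\delta M$ slots at distance at least $2$ from each other and from the labelled vertices. Give their ends distinct labels in $[-\eta L,\eta L]$, in opposite pairs.

**The leafy and mixed cases.** Call the components of $T-B$ *pieces*, ignoring the $o(M)$ that are single leaves. Choose disjoint families $\mathcal P_1,\dots,\mathcal P_4$ of pieces as follows. Each of the first two has $(1+o(1))\delta M$ vertices, including at least $c\delta M/3$ leaves. In each of the last two, $\sum_v(d(v)-1)=(1+o(1))\gamma M$. The last two families thus have $O(\gamma M)$ vertices.

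Take the parents of leaves in $\mathcal P_1$ that lie in the bipartition class carrying more of these leaves. Sort them by number of leaves and match consecutive ones. From each matched couple put equally many leaves into $X$, as many as possible. By (a), $|X|=\Theta(\delta M)$.

Give each couple *nominal* labels $x,-x$, with $x$ chosen independently from the uniform measure $u$ on $[-\eta L,\eta L]$. Let $\nu$ be the distribution of the nominal end label of a uniformly random slot. By (a), Hoeffding's inequality and a union bound over a polynomially fine net, with high probability
$$\Big|\sum_{x\in J}(\nu(x)-u(x))e^{i\theta x}\Big|\le M^{-\varepsilon/3}\quad\text{for all intervals }J\text{ and all }\theta\in\mathbb R.\tag{1}$$

Call a matched parent *spoilt* if its nominal label, or the colour this creates on an edge to $B$, clashes with another such element or one used in $B$. The unspoilt parents provisionally take their nominal labels.

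Go through the other non-leaves of $\mathcal P_1$, including spoilt ones, from the root down. Give each a uniformly random label in $[-\eta L,\eta L]$ among those causing no clash at the vertex itself or on its edges to its parent and to $B$. If this causes a clash on the edge to an unspoilt child, declare that child spoilt. It is relabelled in its turn.

Each parent is spoilt with probability $O(\delta)$. Call a pair of slots spoilt if either end is spoilt. Fix an outcome satisfying (1) in which only $O(\delta)|X|$ slots are spoilt. In the next lemma, all slots are taken with their nominal end labels.

### 4.2. Switchers

A quadruple $(y_1,y_2;y_3,y_4)$ of distinct elements of one kind, called *terminals*, is *admissible* if
$$y_1+y_2=y_3+y_4,\qquad |y_1|,|y_2|\le L',\qquad |y_3|,|y_4|\le0.4L.$$
A *switcher* for it is a set $Q$ of slots and non-terminal elements whose slots can be filled in two ways. One uses exactly the elements of $Q\cup\{y_1,y_2\}$, and the other uses exactly those of $Q\cup\{y_3,y_4\}$.

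For a set $F$ of slots and elements, put $\|F\|=|F\cap X|/|X|+|F\setminus X|/M$.

**Lemma 4.1.** *There is $K=K(\varepsilon,\eta)$, and for each admissible quadruple a random set $Q$ of at most $K$ slots and elements of $I$, such that the following hold.*

- *(S1) With probability $1-o(1)$, $Q$ is a switcher. If no two terminals are opposite and none is the colour $0$, then also $Q\cap-Q=\emptyset$ with probability $1-o(1)$.*
- *(S2) Any given slot or element lies in $Q$ with probability $O(M^{-\varepsilon/3})$.*
- *(S3) Each $F$ has a symmetric set $\partial F$ of at most $M^{-\varepsilon/4}|F|$ elements such that $\mathbb P(Q\cap F\neq\emptyset)\le K\|F\|+o(1)$ whenever no terminal lies in $\partial F$. If the elements of $F$ have absolute value at most $r$, then those of $\partial F$ have absolute value at most $r+4\eta L/\varepsilon$.*

*In the path-like case, $\partial F=\emptyset$.*

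*Proof.* **The path-like case.** Choose the slots uniformly at random. Below, each $*$ is an independent uniform label in $[-L/100,L/100]$. The parameters $a,b$ are independent and uniform in an interval of length $L/100$.

If the terminals are labels, put $e=y_1-y_4$ and fill two slots with
$$*,*,a,y_1,b,*,*\qquad\text{and}\qquad *,*,a+e,y_2,b+e,*,*.$$
Replacing $y_1,y_2$ by $y_3,y_4$ preserves the set of colours.

If the terminals are colours, fill one slot with
$$*,\ a,\ y_1-a,\ *,\ y_3-a,\ a+y_2-y_3,\ *.$$
Reversing the middle three labels replaces the colours $y_1,y_2$ by $y_3,y_4$.

Each of the sets $\{0,y_1,y_3,y_1-y_4\}$ and $\{0,-y_1,-y_3,y_2-y_3\}$ has diameter at most $1.41L$. So the interval for $a,b$ can be chosen to keep every element of $Q$ in $I$.

Every element of $Q$ is a non-constant affine function of the parameters, with atoms $O(1/L)$. No two elements of one kind are identically equal. Two are identically opposite only in the second construction, and only when a terminal is $0$. All three properties follow.

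**The other cases.** Exchanging the label $y$ with the colour $-y$ for all $y$ preserves the fillings of every slot. So we may assume that the terminals are labels.

Put $k_0=\lceil3/\varepsilon\rceil+2$ and $k=\lceil1/\eta\rceil$. For the restrictions $\nu_J,u_J$ to an interval $J$, and for fixed $r\ge k_0$, expanding the $r$th power and using (1) and Parseval's identity gives
$$\|\nu_J^{*r}-u_J^{*r}\|_\infty\le\int|\hat\nu_J^{\,r}-\hat u_J^{\,r}|=O\big(M^{-\varepsilon/3}/L+M^{-(r-1)\varepsilon/3}\big)=o(1/L).\tag{2}$$

Let $J$ have centre $(y_3-y_1)/2k$ and radius $L/100k^2$. Sample $z_1,\dots,z_{2k}$ from $\nu$, conditioned on lying in $J$ and having sum $y_3-y_1$. By (2), this condition has probability $\Omega(1/L)$. Also by (2), the joint law of any $2k-k_0$ of the $z_j$ is at most a constant times the product of copies of $\nu$.

Choose a uniformly random slot $\sigma_j$ with end label $z_j$ for odd $j$, and $-z_j$ for even $j$. Put
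$$v_i=y_1+z_1+\dots+z_{2i},\quad v_i'=y_1+y_2-v_i,\quad c_i=v_{i-1}+z_{2i-1},\quad c_i'=v_{i-1}'-z_{2i}.$$
Let $Q$ consist of the slots, the colours $c_i,c_i'$ for $1\le i\le k$, and the labels $v_i,v_i'$ for $0<i<k$. The first filling gives $\sigma_{2i-1},\sigma_{2i}$ the labels $v_{i-1},v'_{i-1}$. The second gives them $v_i',v_i$. Both use the colours $c_i,c_i'$.

Each element of $Q$ lies within $L/50k$ of a point dividing the segment from $y_1$ to $y_3$, or from $y_2$ to $y_4$, in a ratio $j:2k-j$ with $0<j<2k$. Hence it lies in $I$.

Consider the event that two elements of one kind, or two of the $z_j$, agree up to sign. It is a linear equation in the $z_j$ with coefficients in $\{-2,\dots,2\}$. These coefficients are not all equal, except for the equation $v_i=-v_i'$, which requires $y_1+y_2=0$. Subtracting a multiple of $\sum z_j=y_3-y_1$ makes at least $2k/5\ge k_0$ of them vanish. So the event has probability $O(\max\nu)=O(M^{-\varepsilon/3})$.

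Each element of $Q$ is also a terminal plus or minus a sum of between $1$ and $k$ of the $z_j$. Since $\nu$ is symmetric, its law is at most a constant times a translate of some $\nu^{*j}$ by a terminal. Each slot is chosen with probability $O(1/|X|)$. This proves (S1) and (S2).

Let $F'$ be the set of integers that occur in $F\cup-F$ as elements. Let $\partial F$ consist of the labels and colours $y$ for which
$$\nu^{*j}(F'-y)>|F'|/\eta L+M^{-\varepsilon/6}\quad\text{for some }1\le j<k_0.$$
By (1) and Parseval's identity, $\sum_y|(\nu^{*j}-u^{*j})(F'-y)|^2\le j^2M^{-2\varepsilon/3}|F'|$. This gives the bound on $|\partial F|$. The set $\partial F$ lies within distance $k_0\eta L$ of $F'$. For $j\ge k_0$ we have $\nu^{*j}=O(1/L)$ by (2). So (S3) holds. ∎

### 4.3. The absorber

Let $F_0$ consist of the elements used so far, their negatives, the label and colour $0$, and the spoilt slots. Put $F_i=\partial F_{i-1}$, and call the elements of $F_1\cup F_2\cup\cdots$ *bad*.

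By (S3), $F_i$ is empty for $i>5/\varepsilon$, and there are $o(M)$ bad elements. The elements of $F^*=\bigcup_{i\ge0}F_i$ lie in $[-L/25,L/25]$, and $\|F^*\|=O(\delta)$. Also by (S3), if a quadruple has no bad terminal, then its set $Q$ avoids $F^*$ with probability at least $1/2$.

We reserve disjoint random classes $R_0,\dots,R_3$. Each pair of elements in $I\setminus F^*$ goes into $R_0$ with probability $\delta$, and into each other class with probability $p$. Each unspoilt pair of slots goes into $R_0$ with probability $\delta$, and into each of $R_1,R_2$ with probability $\xi$. All choices are independent.

With high probability, the classes have their expected sizes up to $o(M)$, and the following hold.

- **(R1)** For every admissible quadruple without bad terminals, $\mathbb P(Q\subseteq R_0)\ge\delta^K/4$ and $\mathbb P(Q\subseteq R_2)\ge\xi^K/4$.
- **(R2)** Take an interval $J\subseteq I$ of length at least $M^{\varepsilon/2}$, and at most six forms $\pm y+a$, each designated a label or a colour. Suppose that at least half of the $y\in J$ put all the forms in $I\setminus F^*$. Then at least $p^6|J|/4$ values put them all in $R_1$. The same holds for $R_3$.

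Indeed, there are polynomially many assertions. In each, the squared Lipschitz constants of the relevant proportion sum to $O(M^{-\varepsilon/3})$, using (S2) for (R1). So McDiarmid's inequality applies. Fix such classes, and let $R$ be the set of elements of $R_1\cup R_2\cup R_3$.

**Lemma 4.2.** *Let $j=0$ and take $O(pM)$ admissible quadruples, or let $j=2$ and take $O(\gamma M)$. Suppose that no terminal is bad or in $R_j$, and that each element is a terminal at most $100$ times. Then the quadruples have switchers $Q\subseteq R_j$ satisfying the conclusions of (S1), with the sets $Q\cup-Q$ pairwise disjoint.*

*Proof.* We apply Theorem 3.3. An edge consists of a quadruple and the pairs meeting one of its suitable switchers. Consider $r$ quadruples and a union $F$ of at most $2Kr$ pairs. Since $|\partial F|<r/100$, one of the quadruples has no terminal in $\partial F$. Its random set $Q$ meets $F$ with probability at most $K\|F\|+o(1)$. By the hierarchy of constants, this is less than half the relevant bound in (R1). So a suitable switcher avoids $F$. ∎

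**Using up the bad elements.** In the leafy and mixed cases, we next use all unused bad elements, and the colour $0$ if it is unused, on leaves of $\mathcal P_2$.

Label the non-leaves of $\mathcal P_2$ greedily. Suppose that we reach a parent with $d$ leaves while $r$ of these elements remain. At least half of them are of one kind. If the parent gets label $x$, then using a label $y$ requires the colour $y+x$, and using a colour $y$ requires the label $y-x$. For each $y$, this companion is unavailable or bad for only an $O(\delta)$ proportion of the choices of $x$. By averaging, some valid $x$ lets us use $\min(d,\lceil r/4\rceil)$ of the elements.

The case $d>r/4$ arises $O(\log M)$ times, and involves $o(M)$ leaves in total by (a). So the process uses all the elements before the leaves run out.

Call a vertex *late* if it lies in a slot of $R_1\cup R_2$, lies in $\mathcal P_3\cup\mathcal P_4$, or is one of the two leaves set aside. Let $h_V$ be half the number of late vertices, and $h_C$ half the number of edges meeting them, both rounded down. Both are $O(\xi M)$.

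**Lemma 4.3.** *There are a set $X_0$ of slots that are not late, and a set $D\subseteq I\setminus R$ of unused elements, both of size $O(pM)$, with the following property. For every symmetric $R'\subseteq R$ consisting of $h_V$ pairs of labels and $h_C$ pairs of colours, $X_0$ can be filled using exactly $D\cup(R\setminus R')$.*

*Proof.* We describe the construction for labels, and add a disjoint one for colours. All new slots and pairs are chosen greedily outside $F^*$ and the classes.

Suppose that $R$ has $z$ pairs of labels. Take the graph from Lemma 3.4 with $h=z-h_V$, and delete vertices of $U''$ until $z$ remain. Identify these with the pairs of labels in $R$. Identify $U'$ with new pairs of labels.

Consider a vertex of $U$, with neighbours $N_1,\dots,N_j$. Choose a new pair of slots $\pm\sigma$. Choose disjoint symmetric sets $G_1,\dots,G_j$ in $[-0.4L,0.4L]$, each consisting of the elements of a filling of $\sigma$ and of its negative, which fills $-\sigma$. Choose a new symmetric set $E$ such that $E\cup N_i$ has as many labels and as many colours as $G_i$. For each $i$, match the pairs of $E\cup N_i$ to pairs of $G_i$ of the same kind. Each match is an admissible quadruple.

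Lemma 4.2 supplies disjoint switchers in $R_0$ for all these quadruples. Given $i$, we can fill $\pm\sigma$ with $G_i$, let the switchers with index $i$ use $E\cup N_i$, and let those with index $i'\ne i$ use $G_{i'}$. So the slots belonging to this vertex of $U$ can use a fixed set together with any one of $N_1,\dots,N_j$.

Let $D$ consist of these fixed sets and $U'$. The perfect matchings from Lemma 3.4 give the required fillings. ∎

From now on only $D\cup R$ is reserved. Greedily label the remaining vertices in $\mathcal P_1\cup\mathcal P_2$ and in slots, except for the late vertices and those of $X_0$.

We record how sums behave. A pair in $R$ is *fresh* if neither of its elements is used. At any later stage, let $W_V\subseteq V+t$ and $W_C\subseteq C+t$ consist of the unused elements outside $D$ and outside fresh pairs. An edge is *waiting* if it joins a labelled vertex to an unlabelled vertex outside $X_0$. Let $\omega$ be the sum of the labels at the labelled ends of waiting edges. Then
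$$\lambda\sum W_V-\sum W_C+\omega=\Lambda(t):=\lambda\sum(V+t)-\sum(C+t)+\sum_{v\text{ labelled}}(d(v)-\lambda)\phi(v).\tag{3}$$

To see this, note that the used colours sum to $\sum d(v)\phi(v)-\omega-\omega_0$, where $\omega_0$ is the sum of the end labels over the slots of $X_0$. Any filling from Lemma 4.3 shows that the colours in $D$ sum to $\omega_0$ plus $\lambda$ times the sum of the labels in $D$. Symmetric sets contribute nothing, and (3) follows. Note also that an empty pair of slots contributes $0$ to $\omega$.

### 4.4. Embedding almost everything

The *bulk* is the set of unlabelled vertices which are neither late nor in $X_0$.

**Lemma 4.4.** *All but $o(M)$ vertices of the bulk can be labelled using elements of $I\setminus(D\cup R)$. Each remaining bulk vertex has at most one labelled child, and its labelled neighbours have labels of absolute value at most $0.6L$.*

We write $Y$ and $Z$ for the sets of unused labels and colours in $I\setminus(D\cup R)$. Each misses $O(\delta M)$ points of $I$. By the choice of $h_V$ and $h_C$, the size of $Y$ is within $o(M)$ of the number of unlabelled bulk vertices. Similarly, $|Z|$ is within $o(M)$ of the number of edges meeting them.

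*Proof in the leafy case.* Split $Y$ at its median into $Y_1,Y_2$, and split $Z$ likewise. For some $L_1=L/2+O(\delta M)$, the sets $Y_1,Z_1$ lie within distance $L_1$ of $-L/2$, and $Y_2,Z_2$ lie within distance $L_1$ of $L/2$.

Label the $o(M)$ non-leaves of the bulk from the root down. At a vertex $v$, all but $O(\delta M)$ labels in $[-L_1,L_1]$ are valid, meaning that the label and the new colours are unused elements of $Y$ and $Z$. Choose $i\in\{1,2\}$ uniformly. Tilt the uniform measure on the valid labels so that its mean is the mean of $Z_i$ minus the mean of $Y_i$.

After translating $Y_i$ and $Z_i$, Lemma 3.6 gives a random couple $(x,y)$ in which $x$ has this tilted law, $y$ is uniform on $Y_i$, and $x+y$ is uniform on $Z_i$. Sample $x$ and use it as the label of $v$. For each leaf $\ell$ at $v$, give the hyperedge $\{\ell,\text{label }y,\text{colour }x+y\}$ the conditional probability of $y$ given $x$ as its weight. These weights are $O(1/M)$.

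The expected contribution of each vertex $v$ to the loads is uniform on $Y$ and on $Z$, up to a factor $1+o(1)$. Its actual contribution to any load is $O(M^{-\varepsilon})$, by (a). By Azuma's inequality, all loads are at most $1+o(1)$. Pairs have load $O(M^{-\varepsilon})$, because parents have distinct labels.

Deleting the elements used by non-leaves costs $o(M)$ weight. Theorem 3.2 now labels all but $o(M)$ of the leaves. ∎

*Proof in the mixed and path-like cases.* Apply Lemma 3.5 with $s=1/\delta$ and with $S_0$ the complement of the bulk. Greedily label the $O(\delta M)$ vertices of $S\setminus S_0$, and update $Y$ and $Z$.

Let $H$ be the forest on the remaining bulk, and let $e$ be the number of edges meeting it. A vertex $v\in H$ is *attached* if it has a labelled neighbour. That neighbour is unique, and its label $x_v$ lies in $[-\eta L,\eta L]$.

Every non-leaf of $H$ has a child. All but $O(\delta M)$ of these children lie in $H$ and are unattached. So $H$ has at least $cM/2$ unattached vertices and at least $cM/2$ edges.

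**Means.** There are numbers $\mu_v=O(\eta L)$ with
$$\sum_{v\in H}\mu_v=\frac{|H|}{|Y|}\sum Y,\qquad \sum_{v\in H}d(v)\mu_v+\sum_{v\text{ attached}}x_v=\sum Z+o(M^2).\tag{4}$$

In the mixed case, give all leaves one value and all non-leaves another. Both classes have size at least $cM/2$, so the two equations have a solution of the required size.

In the path-like case, let every $\mu_v$ be the mean of $Y$. All degrees in $H$ are $2$, and $\sum_{v\in T}|d(v)-2|=o(M)$. So $\Lambda(0)=o(M^2)$, and (4) follows from (3).

**A fractional embedding.** For attached $v$, let $\alpha_v$ be the tilt with mean $\mu_v$ of the uniform measure on $\{y\in Y:y+x_v\in Z\}$. Its non-zero atoms are $(1+O(\eta))/|I|$. In particular,
$$\sum_{v\text{ attached}}\alpha_v(y)\le1-c/3\quad\text{for every }y.$$

Subtract these measures from the uniform measure of mass $|H|$ on $Y$, and normalise the remainder to a probability measure $\beta$. Subtract their translates by $x_v$ from the uniform measure of mass $e$ on $Z$, and normalise to obtain $\zeta$. Both remainders are non-negative, and $\beta,\zeta$ are $(O(1/c),O(\eta))$-flat.

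For unattached $v$, let $\alpha_v$ be the tilt of $\beta$ with mean $\mu_v$. For an edge $vv'$ of $H$, Lemma 3.6 couples $\alpha_v$ and $\alpha_{v'}$ so that the sum has the law of the tilt of $\zeta$ with mean $\mu_v+\mu_{v'}$. Since $H$ is a forest, these couplings define a random labelling of each component $H'$ as a Markov chain. Each outcome has probability $O(M^{-|H'|})$, and the labelling is rainbow with probability $1-O(1/M)$.

For each rainbow outcome, form a hyperedge from $H'$ and the elements used, with its probability as its weight. By (4), every load is at most $1+o(1)$.

For a labelled vertex $b$, let $n_b$ be its number of neighbours in $H$. The attachments at $b$ contribute $O(n_b/M)$ to the load of each set $\{\text{label }y,\text{colour }y+\phi(b)\}$. All other contributions to the load of any two hypergraph vertices total $O(1/M)$, since they involve linearly independent functions of the labels.

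**Removing large pair loads.** Fix $\theta>0$. By pigeonhole, there are $N\ge1/\theta$ and $\kappa\ll1/N$, from a finite list depending only on $\theta$ and our constants, such that the numbers $n_b\in(\kappa M,M/N)$ sum to at most $\theta M$. Discard the components adjacent to those $b$. Call $b$ *heavy* if $n_b\ge M/N$. By (c), heavy vertices have labels $O(N^3)$.

For heavy $b$, put $\ell_b(y)=\sum_{v\in N(b)\cap H}\alpha_v(y)$ and $p_b=\max_y\ell_b(y)$. The bound on the atoms of $\alpha_v$ gives $\sum_b p_b\le1-c/3$.

Divide $\mathbb Z$ into blocks of length $N^4$. Independently give each block type $b$ with probability $p_b$, and otherwise no type. In a block of type $b$, consider each label $y$ for which $y+\phi(b)$ lies in the same block. *Tie* it to the colour $y+\phi(b)$ independently with probability $\ell_b(y)/p_b$.

Discard hyperedges in which the label and colour of a heavy attachment lie in different blocks. Also discard those in which any other two elements share a block. This costs weight $O(M/N)+O_N(\kappa M)$.

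Call a remaining hyperedge *consistent* if the label and colour of each heavy attachment are tied to each other, and all its other elements are untied. This is an intersection of boundedly many independent events, each of probability $\Omega(1/N)$. Keep the consistent hyperedges, dividing each weight by the probability of consistency. Merge each tied label and colour into one vertex. All pair loads are now $O_N(\kappa)$, and the expected total weight is unchanged.

Condition on the block of a given vertex. If it is a tied couple of type $b$, its expected load is at most $\ell_b(y)/\ell_b(y)=1$. Suppose instead that it is an untied element, which had probability $q$ of being tied. Its original load outside heavy attachments was at most $1-q+o(1)$, so its expected new load is at most $1+o(1)$. Components have expected load at most $1$.

In each case the variance is $O_N(\kappa)$. Indeed, two hyperedges through the vertex are independent unless they meet a common further block.

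By Chebyshev's inequality, deleting the vertices of load above $1+\theta$ costs $O(\theta M)$ weight in expectation. Divide all weights by $1+\theta$ and apply Theorem 3.2. This labels all but $O(\theta M)$ components, and $\theta$ was arbitrary. ∎

### 4.5. Completing the embedding

We now use fresh pairs, taken from $R_1$ unless stated otherwise. At most $O(\xi M)$ pairs ever cease to be fresh, and $F^*$ has $O(\delta M)$ elements. So (R2) allows us to choose a parameter from any interval of length $L/1000$ on which the forms stay in $I$.

In particular, take two non-adjacent vertices of degree at most $2$ whose neighbours all have labels in $[-L/100,L/100]$. We can label them $y$ and $s-y$ for any prescribed $|s|\le1.1L$, with $y$ close to $s/2$. Call this a *double move*.

First label the remaining $o(M)$ bulk vertices, from the root down, with labels in $[-L/100,L/100]$. Now $|W_V|+|W_C|=o(M)$.

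**Step 1: making $\Lambda(t)=0$.** In the path-like case, $\Lambda(t)=\Lambda(0)+(M+1)t$. Also $|\Lambda(0)|/M$ is at most a constant times the sum of $M^{1/10}$ and the number of leaves. So some $|t|\le t_0$ has $|\Lambda(t)|\le(M+1)/2$. A double move on the two late leaves makes $\Lambda(t)$ zero.

In the other cases, $\Lambda(t)=\Lambda(0)+t$. The waiting edges outside slots all start in $B$, so (3) gives $\Lambda(0)=o(M^2)$. Label the non-leaves of $\mathcal P_3$ with labels in $[-0.16L,-0.14L]$.

List the non-leaves of $\mathcal P_4$ from the root down as $v_1,\dots,v_r$. Put $w_i=d(v_i)-1$ and $s_i=\sum_{j>i}w_j$. After labelling $v_i$, for $0\le i<r$, we maintain
$$y_i:=-\Lambda(0)/s_i\in[0.1L,0.2L].$$
This holds for $i=0$. Giving $v_i$ the label $y_{i-1}+a$ results in $y_i=y_{i-1}-aw_i/s_i$. So there is an interval of permissible labels, inside $[0.05L,0.25L]$, of length $\min(1,s_i/w_i)L/20$.

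If $s_i\ge w_i$, choose the label using $R_1$. There are only $O(\log M)$ other steps, and for these we use $R_3$. Here (R2) applies, because the interval has length at least $M^{\varepsilon/2}$ by (a), and the label and its colours are at least $0.05L$, hence outside $F^*$.

Finally, use $R_3$ to give $v_r$ a label within $M^{\varepsilon/2}$ of $y_{r-1}$. Now $|\Lambda(0)|\le t_0$, and we take $t=-\Lambda(0)$. Label the leaves of $\mathcal P_3\cup\mathcal P_4$, which does not change $\Lambda$.

In all cases, only slots now remain unlabelled, and $|W_V|+|W_C|=O(\gamma M)$. By (3), $\lambda\sum W_V=\sum W_C$.

**Step 2: making both sums zero.** We can fill a pair of slots from $R_1$ so that the new labels have any prescribed sum $s$ with $|s|\le L/2$. Label all but the middle vertex of each slot with labels in $[-L/100,L/100]$, and finish with a double move. This changes $\sum W_V$ by $-s$, and preserves $\Lambda(t)=0$.

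After $O(\gamma M)$ such operations, $\sum W_V=0$, and hence $\sum W_C=0$. Both sets still have size $O(\gamma M)$. Their sizes are even, by counting: the empty late slots come in pairs, and $X_0$ uses $D$ and a symmetric set.

**Step 3: zero-sum sets of size four.** Let $W$ be $W_V$ or $W_C$. We partition $W$, together with $O(\gamma M)$ fresh pairs, into zero-sum sets of size four. A pair ceases to be fresh once it is chosen. Begin by adding three fresh pairs to $W$.

While some $w\in W$ has $|w|>L/100$, choose $r_1,r_2,r_3$ from three fresh pairs, each within $L/500$ of $-w/3$, with sum $-w$. Record $\{w,r_1,r_2,r_3\}$, and replace $w$ in $W$ by $-r_1,-r_2,-r_3$. Since $|r_i|\le0.54|w|$, the process increases $|W|$ by at most a constant factor.

Order the resulting set as $w_1,\dots,w_{2r}$, with all partial sums in $[-L/100,L/100]$. For $i\in\mathbb Z_r$, we choose $a_i\in[0.2L,0.21L]$ and put
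$$b_i=\lfloor L/2\rfloor+w_1+\dots+w_{2i}-a_i,\qquad c_i=w_{2i-1}+a_{i-1}-a_i.$$
Choose $a_0,\dots,a_{r-1}$ in turn so that all the $a_i,b_i,c_i$ lie in different fresh pairs. This is possible by (R2). The three sequences have disjoint ranges of absolute values. The last choice determines both $c_{r-1}$ and $c_r$, and we avoid the one value of $a_{r-2}$ that would force $c_{r-1}=-c_r$.

For each $i$, record the zero-sum sets
$$\{w_{2i-1},a_{i-1},-a_i,-c_i\}\qquad\text{and}\qquad\{w_{2i},b_{i-1},-b_i,c_i\}.$$

**Step 4: absorption.** Each recorded set meets four different pairs. It can be written as $\{z_1,z_2,z_3,z_4\}$ with $z_3,z_4\in R_1$ and $|z_3|,|z_4|\le0.4L$. So $(z_1,z_2;-z_3,-z_4)$ is admissible. No terminal is bad or is the colour $0$, since those elements have been used.

Lemma 4.2 gives switchers $Q\subseteq R_2$ with $Q\cap-Q=\emptyset$. Fill the slots of $Q$ using $z_1,z_2$. Fill the slots of $-Q$ with the negative of the other filling, which uses $z_3,z_4$. This uses the recorded set and a symmetric part of $R_2$.

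For each remaining pair of late slots, fill one using elements of different fresh pairs, and fill its partner with their negatives.

Now only $X_0$ is unfilled. The unused elements of $V+t$ and $C+t$ form $D\cup(R\setminus R')$ for a symmetric set $R'$. By counting, $R'$ has $h_V$ pairs of labels and $h_C$ pairs of colours. Lemma 4.3 completes the labelling, and Theorem 2.1 is proved. ∎

## 5. Trees dominated by stars

It remains to prove Theorem 2.2. In parts (i) and (ii), the tree left after deleting the large stars is bounded but arbitrary. So these parts need exact constructions.

We use the following rule. We hold two *tokens* $c_-\le0<c_+$, which are colours we may still use. A *move* labels a vertex from a neighbour with label $x\ne0$:

- if $x>0$, the vertex receives $c_--x$, which becomes the new $c_-$;
- if $x<0$, it receives $c_+-x$, which becomes the new $c_+$.

The edge between them has the old token as its colour. Successive negative labels decrease, and successive positive labels increase.

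### 5.1. One large star

Put the label $0$ on the centre of the largest star. If the rest of the tree is labelled as in the next lemma, and $n$ is large, then the leaves of that star can take all remaining residues. So the lemma proves Theorem 2.2(i).

**Lemma 5.1.** *Every tree with a root $r$ has a rainbow labelling by integers in which $r$ has label $0$ and every colour is also a label.*

*Proof.* We may use half-integers and double at the end. Leaves at $r$ can be given new labels at the end, so assume that there are none and that $r$ has a child.

In each case below we postpone a set $D$ of vertices, closed under taking descendants. Give the children of $r$ outside $D$ distinct positive integer labels, and take a larger integer $z$. List the other vertices outside $D\cup\{r\}$ as $v_1,\dots,v_k$, parents first. Give $v_1$ the label $z$, and give each later vertex the colour of the edge from its predecessor to that predecessor's parent. Let $s$ be the next value of this increasing sequence, with $s=z$ if $k=0$.

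All labels so far are distinct and less than $s$. With tokens $0$ and $z$, we have the identity of multisets
$$\text{colours}+\text{tokens}=\text{labels}+\{s\}.$$
Moves preserve this identity. We will give some vertex the label $s$ and spend one token. The colours will then be contained in the labels as multisets, so we only need the labels to be distinct.

Call a non-leaf *thin* if it has at most one non-leaf child. The subtree of a thin vertex $y$ can be labelled as follows. Give $s$ to a child of $y$, the non-leaf child if there is one. Label that child's subtree by moves, then $y$, then the other leaves at $y$. At the end, $y$ carries the negative token.

*Case 1: a child $y$ of $r$ is thin.* Let $D$ be the subtree of $y$, and label it as just described. The edge $ry$ spends the negative token. New negative labels are at most $-s$, so positive labels made by moves exceed $s$. All labels are distinct.

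Otherwise, take a deepest leaf, with parent $b'$, grandparent $b$ and great-grandparent $a$.

*Case 2: $b$ or $a$ is not thin.* Let $v=b$ if $b$ is not thin, and $v=a$ otherwise. Then $v\ne r$. It has a thin child $y$, and another child $v'$ with a child $w$ whose own children, if any, are leaves. Let $D$ consist of the proper descendants of $v$.

If $v$ is a child of $r$, give it the label $s-1/2$ instead of its original one. Otherwise, list $v$ last, and let $v_1$ be a grandchild of $r$ off the path to $v$. This is possible because no child of $r$ is thin. In both situations, the label $x$ of $v$ is the largest so far, and
$$x<s<z+2x,\qquad s\ne z+x.$$

Starting with $v'$, which receives $-x$, use moves to label all of $D$ outside the subtrees of $y$ and $w$. Then label the subtree of the thin vertex $y$. Give $w$ the label $\phi(y)+x$. The edge $vy$ has colour $\phi(w)$, and $v'w$ has colour $\phi(y)$, which spends the negative token. Label the children of $w$ by moves with the positive token.

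The label of $w$ lies strictly between $\phi(y)$ and the preceding negative token, because $0<x<s$. Each positive label made by a move is either $z+x$ or greater than $s$. So all labels are distinct.

*Case 3: both $b$ and $a$ are thin.* Then $a$ is neither $r$ nor a child of $r$, so its parent has a label $x$ with $0<x<s$. Let $D$ be the subtree of $a$, and let $w$ be a leaf at $b'$.

Give $b$ the label $s$. Starting with $b'$, label the rest of its subtree except $w$ by moves. The negative labels are $-s,\dots,-js$ for some $j$. Label $a$ by a move from its parent, so that $\phi(a)=-js-x$, and put $\phi(w)=\phi(a)+s$. The edge $ab$ has colour $\phi(w)$, and $b'w$ spends the negative token. Label the leaves at $a$ by moves.

The labels of $a$ and $w$ are negative and are not multiples of $s$. Positive labels made by moves exceed $s$. Again all labels are distinct. ∎

### 5.2. Two large stars

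*Proof of Theorem 2.2(ii).* Let $x_1,x_2$ be the centres of the two largest stars, and let $P$ be the path between them. Let $T'$ be $T$ without the leaves at $x_1,x_2$. It has bounded size.

Suppose first that every vertex is within distance $1$ of $P$. Then $T$ is a caterpillar, and the labelling of Graham and Sloane [6] applies. Draw the two vertex classes on parallel lines without crossings, and number the first line and then the second. The colours are consecutive integers.

Otherwise, label $x_1,x_2$ by $0,1$ and take tokens $0,1$. Label the interior of $P$ by moves, starting from $x_2$. The edge of $P$ at $x_1$ spends one token. Let $c$ be the other, and let $[-R,R]$ contain all labels on $P$.

Define parents off $P$ by moving towards $P$. Give the children of $x_1$ in $T'$ distinct labels above $2R$. For each child of a vertex of $P$ with negative label $-g$, take a new interval $[y-g,y]$ above $2R$. Give the child the label $y$, and give $g$ leaves of $x_2$ the labels $y-g,\dots,y-1$. The new colours are exactly the new labels.

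All labels so far are bounded, and the colours are exactly the labels other than $c$. Let $d=d_2-O(1)$ leaves of $x_2$ remain.

List the remaining vertices of $T'$ as $v_1,\dots,v_k$, parents first, ending with a vertex farthest from $P$. Starting from a parameter $z$, label them by the increasing sequence used in Lemma 5.1. All the parent labels involved are positive. The last colour is $\alpha z+\beta$, for bounded integers $\alpha\ge1$ and $\beta$.

Choose $z$ so that $g=n+c-\alpha z-\beta$ lies in $(d-\alpha,d]$. Then $z\ge(d_1-O(1))/\alpha$ is large. Increase the label of $v_k$ by $g$, and give the $g$ labels just below its new label to leaves of $x_2$. Give the $d-g$ labels just below $z$ to the other leaves of $x_2$.

Each new label except the lowest is the colour belonging to the preceding one, and the last colour is $n+c$. The parent of $v_k$ is off $P$, so its label exceeds $2R$ and $\phi(v_k)<n-R$. Hence the labels are distinct modulo $n$, and the colours are distinct and are all labels. The leaves of $x_1$ take the remaining residues. ∎

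### 5.3. Three large stars

*Proof of Theorem 2.2(iii).* Here $m\ge3$. Every quantity of size $m^{O(1)}$ below is less than $d_3/10$ once $C_0$ is large enough.

**Labelling the non-leaves.** We give the three largest centres the labels $0,a,-b$ in some order, with $a,b>0$. The other non-leaves get labels $qs$, where $q\ge m^{10}$ is prime and the values $s$, together with $0$, form a Sidon set in $[-m^3,m^3]$. We require that:

- one of $a,b$ is a power of $q$, and the other is not divisible by $q$;
- $q^2\le a,b\le m^{O(1)}$, and $\max(a,b)/\min(a,b)\le q/m^8$;
- the sum $\Sigma$ of the lengths of all steps lies in $[d_3/2,n-d_3/2]$.

Start with positive values $s$. If $d_1\ge m^{40}d_2$, take $q\in[m^{10},2m^{10}]$, $b=q^2$ and $a=2b+1$. Label the three centres $0,a,-b$ in order of size. Then $d_2\le\Sigma\le d_1/2$.

Otherwise, take $q\in[m^{50},2m^{50}]$ and $b=q^3$, and label them $a,-b,0$. As $a$ varies, $\Sigma$ moves in steps of $d_1\le n-d_3$. So one value of $a$ puts $\Sigma$ in the required interval, and another puts it in the negative of that interval. These values differ by at most $2n/d_1\le4m<q$, so one of them is not divisible by $q$. Both are within $q^2$ of $bd_2/d_1$, which gives the required bounds. Negate all labels if necessary, renaming $a$ and $b$.

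Put $P=a+b$. Define the *time* $\tau(y)\in\mathbb Z_P$ of an integer $y$ by $y\equiv\tau(y)a\pmod P$. Steps of lengths $a$ and $-b$ both advance time by $1$.

Distinct integers $qs,qs'$ with $|s|,|s'|\le2m^3+1$ have times at least $q/2$ apart. Otherwise $q(s-s')=ia-jb$ with $|i|,|j|<q$. Reducing modulo $q$ shows that $i$ or $j$ is zero. This is impossible, since $0<q|s-s'|<\min(a,b)$.

Every label and colour so far has the form $qs$, $qs+a$, $qs-b$ or $a-b$. It follows that the labelling is rainbow. Moreover, its elements fall into *clusters*, one for each $s$, occupying the times from $\tau(qs)$ to $\tau(qs)+2$. Add a phantom colour $c_0=q(2m^3+1)-3P$, forming a cluster of its own. Let $U$ and $U'$ be the sets of labels and colours. Both have size $m$.

**Filling a window.** We construct disjoint paths and cycles with steps $a$ and $-b$. The paths start at the points of $U'\setminus U$ and end at those of $U\setminus U'$. No other point of $U\cup U'$ is visited. Think of these as trajectories of particles as time runs around $\mathbb Z_P$.

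First prescribe what happens during each cluster. Consider a cluster at $y=qs\ne0$, or the phantom cluster. If it has a point in $U\setminus U'$, that point is $y$, and a particle ends there. A particle starts at each point of $U'\setminus U$, and takes steps $a$ until the cluster ends. These particles do not collide, because $y+a$ or $y-b$ is a colour only if $y\in U$.

In the cluster at $0$, a particle ends at $0$. If $a\notin U'$, another arrives at $a+b$ and steps to $a$. If $-b\notin U'$, another arrives at $-a-b$ and steps to $-b$. A particle starts at $a-b$ if this is a colour.

As $|U|=|U'|$, we can consistently have between $3$ and $m+3$ particles between consecutive clusters. Those not involved in a cluster pass it with two steps $a$, at distinct positions between $4P$ and $(m+10)P$.

It remains to join the positions $t_1<\dots<t_k$ after one cluster to the positions $t_1'<\dots<t_k'$ at the start of the next, $\tau\ge q/3$ time units later. Our bounds give $|t_i'-t_i|\le20mP\le\tau\min(a,b)$. At time $j$, put the $i$th particle at
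$$\min\big(t_i+ja,\ t_i'+(\tau-j)b\big).$$
The two terms are congruent modulo $P$, so this is a walk with steps $a$ and $-b$. The positions increase strictly with $i$, so the walks are disjoint. They never go below $\min(t_i,t_i')$.

Realise these steps by leaves. Everything lies in an interval $J=[c_0,c_1]$ of length $m^{O(1)}$. Fill its untouched points with steps of length $0$. We have now used exactly the labels $J$ and the colours $J\setminus\{c_0\}$.

**Placing the other leaves.** Say that a set of steps *tiles with shift $j$* if it can use exactly an interval of labels and the translate of that interval by $j$ as colours. Such tilings can be translated and concatenated.

A single step of length $j$ tiles with shift $j$. So do $y$ steps of length $j+x$ followed by $x$ steps of length $j-y$, for any $x,y>0$. Call both kinds of set *blocks*.

Put $Q=10mP$. Reserve $Q^5$ steps of length $-b$, $Q^7$ of length $a$, and $Q^9$ of length $0$. The other remaining steps form a multiset $E$ whose sum $\Sigma'$ satisfies $0\le\Sigma'\le|E|$.

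The $\Sigma'$ largest members of $E$ have sum at least $\Sigma'$, and the $\Sigma'$ smallest have sum at most $\Sigma'$. Exchanging one member at a time, we split $E$ into $E_0,E_1$ with
$$\Big|\sum_{x\in E_j}(x-j)\Big|\le2P\qquad(j=0,1).$$

Remove blocks of shift $j$ from $E_j$ for as long as possible. At the end, either every length above $j$ or every length below $j$ has multiplicity at most $2P$. There are at most $m$ different lengths, so the displayed bound leaves at most $Q^3$ steps in each $E_j$.

A run of $i$ steps $a$ and a run of $i'$ steps $-b$, in either order, form a self-avoiding walk if $i<b$ or $i'<a$. This is because $a$ and $b$ are coprime. For each leftover step $x$, take the least non-negative solution of $x+ia-i'b=0$. The step and these two runs form a cycle. Together with $O(P^2)$ steps of length $0$, the cycle tiles with shift $0$. The reserve suffices for all these cycles.

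Remove blocks of shift $0$ from the remaining reserved steps $a,-b$ until $i$ steps $a$ and $i'<a$ steps $-b$ remain. By the sizes of the reserves, $ia>i'b$. Arrange them as a walk which first descends and then ascends. Its last point is its highest. Fill the gaps with steps of length $0$. This gives a final tile which uses an interval of labels, the colour just above that interval, and all but one of the colours inside it.

Place the blocks of shift $1$ immediately below $J$, and the final tile immediately below them. Place all tiles of shift $0$, including unused steps of length $0$, above $J$. The labels form an interval of $n$ integers, and the colours are distinct members of that interval. Reducing modulo $n$ completes the proof. ∎

## 6. Concluding remarks

*Small trees.* Our argument gives no useful value of $n_0$. It reduces Conjecture 1.1 to finitely many trees, but does not settle those.

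*Other groups.* Hall's theorem holds in every finite abelian group, but our use of arcs is specific to cyclic groups. For non-cyclic groups, we do not extend the characterisation in [16] to unbounded degrees. The examples in [10] show that a complete answer must include further obstructions. It would be interesting to know whether the three obstructions of [16] are the only ones when $\Delta(T)\le c|G|$, for a small absolute constant $c>0$.

*The missing colour.* Chang, Hsu and Rogers [2] studied labellings in which the unused colour must be $0$, and [16] obtains these for large trees of bounded degree. For odd $n$, Theorem 1.2 gives such a labelling of every large tree, since adding $x$ to all labels adds $2x$ to all colours. For even $n$, our proof does not control the parity of the missing colour.
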